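# Chord diagrams are not reversible over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** The odd Vassiliev conjecture says that, over ℚ, every chord diagram equals its reverse modulo the four-term relation. We show that this is false over ℤ and over every field of odd characteristic. For every N we construct ℤ/N-valued weight systems that change sign under orientation reversal. Hence the odd Vassiliev conjecture and the conjecture that the group of chord diagrams is torsion-free cannot both be true. Over ℚ we prove the odd Vassiliev conjecture through six loops, and an asymptotic form of it at every loop order.

## 1. Introduction

Let $\mathcal A_n$ be the abelian group generated by chord diagrams with $n$ chords on an oriented circle, modulo the four-term and one-term relations. A *weight system* is a homomorphism from $\mathcal A_n$ to an abelian group. The symbol of a Vassiliev invariant of order $n$ is a weight system, and by Kontsevich's theorem every rational weight system is a symbol [1]. Write $\bar D$ for $D$ with the orientation of its circle reversed.

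Three problems have been open since the 1990s [1, 2, 13].

* **Reversibility.** Is $\bar D=D$? Over ℚ this is the *odd Vassiliev conjecture*. It is equivalent to the statement that rational Vassiliev invariants cannot distinguish a knot from its reverse.
* **Torsion.** Is $\mathcal A_n$ torsion-free?
* **Integrability.** Does Kontsevich's theorem hold with arbitrary coefficients?

### Previous results

Let $\mathcal P_{g,\ell}$ be the rational space of connected Jacobi diagrams with $g$ loops and $\ell$ unordered legs, modulo AS and IHX. The odd Vassiliev conjecture is equivalent to $\mathcal P_{g,\ell}=0$ for all odd $\ell$.

Kneissler [8] verified it through degree 12. Dasbach claimed it for $g\le6$, but Moskovich and Ohtsuki [12] found a gap for $g\ge3$. They proved the case $g=3$ and left $g=4,5,6$ open. Kuperberg [10] recently proved the case $g=4$. He had earlier shown that the conjecture would prevent Vassiliev invariants from separating even prime unoriented knots [9].

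Weight systems detect the orientation of two-component string links [7]. For knots, to my knowledge, no such weight system was known with any coefficients. For integrability, Boavida de Brito and Horel [3] proved a $p$-local analogue of Kontsevich's theorem in degrees $n\le p+1$.

### New results

Call a weight system $w$ *odd* if $w(\bar D)=-w(D)$.

**Theorem A.** *For every $N\ge2$ there is a positive even integer $h$ such that, for every $j\ge0$, there is a surjective odd weight system*
$$w:\mathcal A_n\longrightarrow(\mathbb Z/N)^{\binom{j+2}{2}},\qquad n=(j+3)h-1 .$$
*There are also nonzero odd weight systems*
$$\mathcal A_{203}\to\mathbb F_3,\qquad \mathcal A_{3p^3-p^2-p-2}\to\mathbb F_p\quad(p\ge5\text{ prime}).$$
*All of these vanish on products of diagrams of positive degree. In particular, reversibility fails over ℤ and over every field of odd characteristic.*

For an explicit example, take a tetrahedron and put 123, 119 and 99 legs on the three edges of one face. Attach the legs to the circle in any order and expand by STU. The resulting element of $\mathcal A_{343}$ differs from its reverse, even modulo 5.

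**Corollary B.**

1. *Either some rational Vassiliev invariant distinguishes a knot from its reverse, or every finite abelian group embeds in some $\mathcal A_n$.*
2. *If $\mathcal A_{203}$ has no 3-torsion, then a rational Vassiliev invariant of order 203 distinguishes a knot from its reverse.*
3. *For each odd prime $p$, either some $\mathbb F_p$-valued Vassiliev invariant distinguishes a knot from its reverse, or Kontsevich's theorem fails over $\mathbb F_p$.*

**Theorem C.** *Let $\ell$ be odd.*

1. *$\mathcal P_{g,\ell}=0$ for $1\le g\le6$.*
2. *For each fixed $g\ge1$, $\dim\mathcal P_{g,\ell}=O(\ell^{g-3})$.*

For even $\ell$, Dasbach's linearly independent "Pont Neuf" diagrams [5] give $\dim\mathcal P_{g,\ell}\ge c_g\ell^{g-1}$ with $c_g>0$. So at every loop order the odd part is asymptotically negligible.

I do not decide the rational conjecture in general, nor which alternative in Corollary B holds. Theorem A constructs weight systems, and I do not claim that they are symbols of knot invariants.

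### Sources of the ideas

Kuperberg [10] observed that IHX moves on the tetrahedron generate an action of $SL_3(\mathbb Z)$. Symmetric powers of positive degree have no rational coinvariants for this group. Our starting point is that they have many coinvariants modulo $N$, which we construct from Dickson invariants [6]. For related results over finite fields see [11]. The remaining obstacle is that the usual passage from unordered legs to chord diagrams divides by $\ell!$. We replace it by a construction whose only denominator is 24.

Theorem C uses a reduction to symmetrized traces, familiar from the calculation of color factors [14].

## 2. Conventions

A Jacobi diagram is a unitrivalent graph with a cyclic order at each trivalent vertex and at least one leg in each component. Its degree is half its number of vertices. A connected diagram with $g$ loops and $m$ legs has degree $g+m-1$.

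We use Lie notation. An edge is a pairing $(a,b)$, and a vertex with cyclically ordered half-edges $a,b,c$ is $([a,b],c)$. Then AS is antisymmetry and IHX is the Jacobi identity. If $a_1,\dots,a_m$ are all the legs of a diagram $G$, then, over ℤ,
$$\sum_i G(a_1,\dots,[b,a_i],\dots,a_m)=0. \tag{Inv}$$
To see this, attach $b$ to each half-edge in turn. The two terms on each edge cancel by AS, and the three terms at each trivalent vertex cancel by IHX.

A diagram *on the line* is a Jacobi diagram with a total order on its legs. Connectedness always refers to the diagram without the line. The STU relation is
$$(\cdots a\,b\cdots)-(\cdots b\,a\cdots)=(\cdots[a,b]\cdots).$$
If $D$ has $m$ legs, then $\bar D$ is $(-1)^m$ times $D$ with the order of its legs reversed. This operation respects STU and is the usual reversal on chord diagrams.

We use two standard facts, both valid over ℤ [1, 4]. First, STU implies the four-term relation and expresses every diagram on the line as an integer combination of chord diagrams. Second, closing the line identifies chord diagrams on the line and on the circle, modulo the four-term relation.

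## 3. Odd weight systems

### 3.1. Invariant functionals modulo $M$

Let $S^\ell$ be the degree $\ell$ part of $\mathbb Z[z_1,z_2,z_3]$.

**Lemma 1.** *For every $M\ge2$ there is a positive even $h$ such that, for all $j\ge0$, there is an $SL_3(\mathbb Z)$-invariant surjection*
$$\lambda:S^{(j+3)h-3}\to(\mathbb Z/M)^{\binom{j+2}2}.$$
*There are also invariant surjections $S^{201}\to\mathbb Z/9$ and, for each prime $p$, $S^{3p^3-p^2-p-4}\to\mathbb F_p$.*

*Proof.* First let $M=p^r$, $R=\mathbb Z/M$ and $S=R[z_1,z_2,z_3]$. The Dickson invariants [6] are $GL_3(\mathbb F_p)$-invariant polynomials of degrees $p^3-1$, $p^3-p$, $p^3-p^2$. They form a homogeneous system of parameters of $\mathbb F_p[z_1,z_2,z_3]$.

Lift them to homogeneous elements of $S$, and raise each to a positive power divisible by $p^{r-1}$. Call the results $f_1,f_2,f_3$, of degrees $h_1,h_2,h_3$. They are $GL_3(\mathbb Z)$-invariant, because $u\equiv v\pmod p$ implies $u^{p^{r-1}}\equiv v^{p^{r-1}}\pmod{p^r}$.

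Modulo $p$ the $f_i$ are again a system of parameters. So $S/p$ is free over the polynomial ring $\mathbb F_p[f_1,f_2,f_3]$, with a homogeneous basis whose degrees are counted by
$$\prod_{i=1}^3(1+t+\dots+t^{h_i-1}).$$
Lift this basis to $S$. Its products with monomials in the $f_i$ span $S$ over $R$, by Nakayama's lemma. In each degree their number is the rank of that degree of $S$, so they form an $R$-basis. Hence $B=R[f_1,f_2,f_3]$ is a polynomial ring, and $S$ is free over $B$ on the lifted basis.

Exactly one basis element $u$ has the top degree $\ell_0=h_1+h_2+h_3-3$. The others generate the submodule $B\cdot S_{<\ell_0}$, which is stable under $SL_3(\mathbb Z)$. The quotient is $Bu$. The group acts trivially on $B$, and it acts trivially on $Ru$ because it is perfect. So the projection $S\to Bu$ is invariant.

Choose the exponents so that all the $h_i$ equal one even number $h$. Then $Bu$ has rank $\binom{j+2}2$ in degree $(j+3)h-3$. For general $M$, choose one $h$ that works for all its prime-power factors and use the Chinese remainder theorem.

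For $M=9$, the cubes of the Dickson invariants have degrees $78,72,54$, which gives $\ell_0=201$.

For $M=p$ there is a closed formula:
$$\lambda(s)=\text{the coefficient of }(z_1z_2z_3)^{p^3-1}\text{ in }\ s\cdot\det\big(z_i^{\,p^{k-1}}\big)_{i,k=1}^3. \tag{1}$$
The determinant is $SL_3(\mathbb F_p)$-invariant. The coefficient functional is the projection onto the one-dimensional top degree of $\mathbb F_p[z_1,z_2,z_3]/(z_1^{p^3},z_2^{p^3},z_3^{p^3})$. This ideal is stable, so the projection is invariant by perfectness. Finally,
$$\lambda\big(z_1^{p^3-2}z_2^{p^3-1-p}z_3^{p^3-1-p^2}\big)=1. \tag{2}$$
∎

From now on fix an odd $\ell$, an abelian group $A$, and an $SL_3(\mathbb Z)$-invariant surjection $\lambda:S^\ell\to A$. Put $n=\ell+2$. The matrix $-I$ has determinant $-1$ and acts on $S^\ell$ by $-1$. Therefore
$$\lambda(\gamma s)=\det(\gamma)\,\lambda(s)\qquad\text{for all }\gamma\in GL_3(\mathbb Z). \tag{3}$$

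### 3.2. Three-loop diagrams with unordered legs

Let $K$ be the tetrahedron graph, with vertices oriented by its embedding in the oriented sphere. Fix a basis of $H^1(K;\mathbb Z)$.

Let $D$ be a connected three-loop diagram with $\ell$ unordered legs. Its *core* is obtained by pruning all pendant trees and erasing the resulting bivalent vertices. Call $D$ *tetrahedral* if its core is isomorphic to $K$ and each pendant tree is a single leg.

In a tetrahedral diagram, the cyclic order at the base of a leg directs the core edge that carries it. This directed edge is a cellular cocycle. Let $s_D\in\operatorname{Sym}^\ell H^1(D;\mathbb Z)$ be the product of these $\ell$ classes. Choose an isomorphism $\phi$ from $K$ to the core. Let $\epsilon(\phi)$ be $-1$ to the number of vertex orientations that $\phi$ reverses. Define
$$\omega(D)=\epsilon(\phi)\,\lambda(\phi^*s_D).$$
Put $\omega(D)=0$ if $D$ is not tetrahedral.

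**Lemma 2.** *The function $\omega$ is well defined and satisfies AS and IHX. Its values generate $A$.*

*Proof.* The group $\operatorname{Aut}K=S_4$ is generated by reflections of the sphere. A reflection reverses all four vertices, so it has $\epsilon=1$. On a suitable basis of face boundaries of $H_1(K)$ it acts by $(c_1,c_2,c_3)\mapsto(-c_2,-c_1,-c_3)$, which has determinant 1. By (3), $\omega$ is independent of $\phi$.

AS is immediate. The edges of one face give a basis of $H^1(K;\mathbb Z)$, so the classes $\phi^*s_D$ span $S^\ell$ and the values of $\omega$ generate $A$.

The three terms of an IHX relation are the resolutions of a graph $G$ with one four-valent vertex. The number of half-edges at this vertex that survive pruning is 0, 2, 3 or 4.

* **Zero.** No term is tetrahedral.
* **Two.** All terms vanish unless both pendant branches are legs. In that case the term that joins the two legs is not tetrahedral. The other two terms differ only in the order of two legs along an edge, and they cancel.
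* **Three.** All terms vanish unless the pendant branch is a leg. The three terms then put this leg on the three edges directed into a core vertex. The sum of these three cocycles is a coboundary.
* **Four.** We may assume that some term is tetrahedral. In the core of $G$, the four-valent vertex is then joined by edges $a,b$ to a vertex $v$, and by edges $c,d$ to a vertex $v'$. There is one further edge $vv'$.

In the last case the relation reads
$$([a,b],[c,d])+([b,c],[a,d])+([c,a],[b,d])=0.$$
The core of the first term has double edges, so that term contributes zero. Contraction identifies the cohomology of each term with $H^1(G)$, and the other two terms have the same leg polynomial there.

Exchanging the edges $a$ and $b$ is an isomorphism from the core of the second term to the core of the third. It reverses exactly two vertices, namely $v$ and one vertex of the resolution. On the cellular cochains of the core of $G$ it transposes two edges and fixes all vertices, so it has determinant $-1$ on $H^1(G)$. By (3), the two terms cancel. ∎

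### 3.3. Ordering the legs with a bounded denominator

For a rational Lie algebra $L$, symmetrization identifies $U(L)$ with $\operatorname{Sym}(L)$. Let $e_m(a_1,\dots,a_m)$ be the component of $a_1\cdots a_m$ in $\operatorname{Sym}^1L=L$. This is a universal multilinear Lie polynomial. The defining relation of $U(L)$ and its antipode give
$$e_m(\dots,a,b,\dots)-e_m(\dots,b,a,\dots)=e_{m-1}(\dots,[a,b],\dots), \tag{4}$$
$$e_m(a_m,\dots,a_1)=(-1)^{m-1}e_m(a_1,\dots,a_m). \tag{5}$$
Solomon's formula [15] states that
$$e_m=\sum_{\sigma\in S_m}\frac{(-1)^{\operatorname{des}\sigma}}{m\binom{m-1}{\operatorname{des}\sigma}}\;a_{\sigma(1)}\cdots a_{\sigma(m)},$$
where $\operatorname{des}$ counts descents.

The group $\operatorname{Lie}(m)$ of rooted trees with $m$ labelled leaves, modulo AS and IHX, is free abelian on the right-normed brackets ending in $a_m$. The coordinates of a Lie polynomial in this basis are the coefficients of its words ending in $a_m$. Hence
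$$e_1,\qquad 2e_2,\qquad 6e_3,\qquad 12e_4$$
are integral.

**Lemma 3.** *There is an $A$-valued function $w_0$ on connected degree $n$ diagrams on the line with these properties:*

* *It satisfies AS, IHX, and every STU relation whose three terms are connected.*
* *$w_0(\bar D)=-w_0(D)$.*
* *$w_0(D)=24\,\omega(D)$ if $D$ has three loops.*

*Proof.* A connected diagram $D$ of degree $n$ has $m\le n+1=\ell+3$ legs. Let $\pi$ be a partition of its legs into exactly $\ell$ nonempty blocks. Order each block by the line, and put
$$E_\pi=24\bigotimes_{B\in\pi}e_{|B|}(B).$$
Since $\sum_B(|B|-1)\le3$, the sizes of the nonsingleton blocks form one of the lists
$$\varnothing,\quad (2),\quad (3),\quad (4),\quad (2,2),\quad (3,2),\quad (2,2,2).$$
The corresponding denominators $1,2,6,12,4,12,8$ all divide 24. So $E_\pi$ lies in the free abelian group $\bigotimes_B\operatorname{Lie}(B)$.

Graft $E_\pi$ onto the legs of $D$. The result $D*E_\pi$ is an integer combination of connected diagrams, well defined modulo AS and IHX. Each has degree $n$ and $\ell$ unordered legs, and therefore three loops. Define
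$$w_0(D)=\sum_\pi\omega(D*E_\pi).$$
The sum is empty if $m<\ell$. It equals $24\,\omega(D)$ if $m=\ell$. Lemma 2 gives AS and IHX.

For STU, exchange two adjacent legs $a,b$. A partition that separates them contributes equally before and after the exchange. The partitions that do not separate them correspond to the partitions of the legs of the merged diagram. For these, (4) gives the required identity. It holds integrally because $\bigotimes_B\operatorname{Lie}(B)$ is torsion-free.

By (5), reversing the order multiplies $E_\pi$ by $(-1)^{m-\ell}$. Hence $w_0(\bar D)=(-1)^\ell w_0(D)=-w_0(D)$. ∎

### 3.4. Extending to disconnected diagrams

Call a diagram on the line *split* if it is the concatenation of two nonempty diagrams. The next step needs no division.

**Lemma 4.** *Let $w_0$ be an $A$-valued function on connected degree $n$ diagrams on the line that satisfies AS, IHX and the connected STU relations. Then $w_0$ extends uniquely to a function $w$ on all degree $n$ diagrams on the line that satisfies AS, IHX and STU and vanishes on split diagrams.*

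*Proof.* Induct on the number $m$ of legs. A diagram with one leg is connected. Suppose that $w$ has been constructed, with all the stated properties, for fewer than $m$ legs. Fix a disconnected Jacobi diagram $D$ with $m$ legs. We must define $w$ on all orderings of its legs.

*Step 1: solving STU.* The STU relation prescribes the change in $w$ under each adjacent transposition, in terms of values already defined. These changes are consistent if they sum to zero around the Coxeter relations of $S_m$.

* Performing one transposition twice gives zero, by AS.
* Consider disjoint adjacent pairs $ab$ and $cd$. By STU for $m-1$ legs, the two routes differ by $w(\cdots[a,b]\cdots[c,d]\cdots)$ minus itself.
* The two routes from $abc$ to $cba$ give
$$w([a,b]\,c)+w(b\,[a,c])+w([b,c]\,a)\quad\text{and}\quad w(a\,[b,c])+w([a,c]\,b)+w(c\,[a,b]).$$
By STU for $m-1$ legs, their difference is $w([[a,b],c]+[b,[a,c]]+[[b,c],a])$. This is zero by IHX.

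So there is a solution on the orderings of $D$, unique up to an additive constant.

*Step 2: the solution is constant on split orderings.* A transposition on one side of a splitting point does not change the value, because the merged diagram is split. So the value of a split ordering depends only on which components lie on the left and which on the right. It remains to compare the orderings $C_1C_2\cdots C_r$ in which the components come one after another.

If $r\ge3$, any two neighbouring components lie on the same side of some splitting point. They can therefore be exchanged without changing the value.

If $r=2$, move the legs of $C_1$ across all of $C_2$ one at a time, starting with the last. Moving a leg $a$ changes the value by
$$\pm\sum_{b\text{ a leg of }C_2}w_0(\cdots[a,b]\cdots).$$
These diagrams are connected, and the sum vanishes by (Inv) applied to $C_2$. So $C_1C_2$ and $C_2C_1$ have the same value.

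There is thus a unique solution that vanishes on split orderings. By uniqueness it is invariant under isomorphisms of diagrams.

*Step 3: AS and IHX.* The terms of such a relation have the same legs, partitioned into components in the same way. The signed sum of their values is a function of the ordering. It is constant, by STU and the induction hypothesis. It vanishes on split orderings, so it is zero. ∎

### 3.5. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* Apply Lemma 4 to the function of Lemma 3. The function $D\mapsto-w(\bar D)$ is another extension with the same properties, so $w$ is odd.

Since $w$ satisfies STU, it satisfies the four-term relation and descends to the circle. A chord diagram of degree $n\ge2$ with an isolated chord can be cut open to a split diagram, so the one-term relation also holds. Thus $w$ is an odd weight system that vanishes on products.

Every three-loop diagram on the line is an integer combination of chord diagrams. By Lemmas 2 and 3,
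$$24A\subseteq w(\mathcal A_n)\subseteq A. \tag{6}$$

Take $M=24N$ in Lemma 1, and put $\rho=\binom{j+2}2$. By (6), the finite abelian group $w(\mathcal A_n)$ contains $24(\mathbb Z/24N)^\rho\cong(\mathbb Z/N)^\rho$. Every subgroup of a finite abelian group is isomorphic to a quotient of it. Composing $w$ with such a quotient map gives the required surjective odd weight system.

The same argument with $A=\mathbb Z/9$ and $\ell=201$ gives an odd surjection $\mathcal A_{203}\to\mathbb F_3$. For $p\ge5$ take $A=\mathbb F_p$ and the functional (1). ∎

The example in the introduction is (2) with $p=5$. On it, $w=\pm24\ne0$ in $\mathbb F_5$.

*Proof of Corollary B.* Let $O_n=\{D-\bar D: D\in\mathcal A_n\}$, a finitely generated subgroup of $\mathcal A_n$. If an invariant takes equal values on every knot and its reverse, then its symbol vanishes on $O_n$.

If $O_n$ is infinite, some rational weight system is nonzero on it. By Kontsevich's theorem, a rational invariant of order $n$ then detects orientation.

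For an odd weight system, $w(O_n)=2w(\mathcal A_n)$. If every $O_n$ is finite, Theorem A shows that every finite abelian group is a quotient of some $O_n$, and hence isomorphic to a subgroup of it. This proves (1).

The group $O_{203}$ surjects onto $\mathbb F_3$. So it is infinite or has 3-torsion, which proves (2).

A nonzero odd $\mathbb F_p$-valued weight system is nonzero on $O_n$. Any invariant with that symbol therefore detects orientation, which proves (3). ∎

## 4. Rational vanishing

In this section the coefficients are rational, and unordered legs are denoted by $x$.

### 4.1. Wheels and forests

A *wheel* is a diagram $W=\operatorname{tr}(\operatorname{ad}x)^q$ with $q\ge2$ even. Let $W^{(m)}(a_1,\dots,a_m)$ be the sum over all ways of relabelling $m$ distinct legs of $W$ by $a_1,\dots,a_m$. It is symmetric in the $a_i$. By (Inv),
$$W^{(m+1)}([b,x],a_1,\dots,a_m)+\sum_iW^{(m)}(a_1,\dots,[b,a_i],\dots,a_m)=0. \tag{7}$$

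Let $W_1,\dots,W_r$ be wheels, and let $G$ be a diagram with legs coloured by $x,y_1,\dots,y_r$. Define $\langle G\rangle$ by plugging the $m_i$ legs of colour $y_i$ into $W_i^{(m_i)}$, for each $i$.

Let $\mathcal F_r$ be the algebra of forests with leaves coloured by $y_1,\dots,y_r$, modulo AS and IHX. Its product is disjoint union. A *strut* is a tree with two leaves. For a forest $F$, let $\tau(F)$ be its number of trivalent vertices. Let $\hat F$ be the graph obtained by adding vertices $1,\dots,r$ and identifying every $y_i$-leaf with the vertex $i$.

**Lemma 5.** *For $g\ge1$, the space $\mathcal P_{g,\ell}$ is spanned by elements $\langle F\rangle$, for varying $r$ and wheels, where $F\in\mathcal F_r$ is a forest and $\hat F$ is connected. For such an element,*
$$\deg F=g-1,\qquad b_1(\hat F)=g-r,\qquad \ell\equiv\tau(F)\pmod 2. \tag{8}$$

*Proof.* Every connected diagram has the form $\langle G\rangle$ with $r=0$. We reduce a general connected $\langle G\rangle$ by induction, first on the number of trivalent vertices of $G$ and then on its number of $x$-legs.

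Suppose that $G$ contains a cycle. Up to sign, this cycle is $\operatorname{tr}(\operatorname{ad}a_1\cdots\operatorname{ad}a_q)$. Use $[\operatorname{ad}a,\operatorname{ad}b]=\operatorname{ad}[a,b]$ and induction on $q$ to write it as a combination of fully symmetrized cycles of positive length, with iterated brackets attached. A symmetrized cycle of odd length vanishes by reflection. One of even length $q'$ is a multiple of $W^{(q')}$, where $W$ is the wheel with $q'$ legs. Declare it a new wheel. This lowers the number of trivalent vertices of $G$.

Now suppose that $G$ is a forest with an $x$-leaf. A strut $(x,x)$ cannot occur, by connectedness. A strut $(x,y_i)$ can be deleted at the cost of a scalar.

Otherwise the tree containing the leaf has the form $([x,P],Q)$, with $P$ and $Q$ Lie monomials. Distribute $\operatorname{ad}x$ over the leaves of $P$. Terms containing $[x,x]$ vanish. In every other term the $x$-leaf is adjacent to a wheel, and (7) applies. It keeps the number of trivalent vertices of $G$ and removes one $x$-leg. This completes the induction.

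The graph $\hat F$ has Euler characteristic $r-\deg F$, and each wheel adds one loop. This gives the first two formulas in (8). Wheels have an even number of legs, and a tree with $\tau$ trivalent vertices has $\tau+2$ leaves. This gives the third. ∎

### 4.2. At most one cycle outside the wheels

**Lemma 6.** *If $\hat F$ is connected, $b_1(\hat F)\le1$ and $\tau(F)$ is odd, then $\langle F\rangle=0$.*

*Proof.* Call a combination of diagrams a *vector* if it has one labelled leg, and an *operator* if it has two. All other legs are $x$. For a vector $v$, let $Dv$ be the operator obtained by summing over all ways of labelling one more leg.

Applying (Inv) to $v$ gives
$$\operatorname{ad}v=Dv\circ\operatorname{ad}x. \tag{9}$$
Hence $[v,x]=0$. By (9) again, $[v,v']=0$ for any two vectors. Applying (Inv) to an operator, with $b=v$, now shows that $\operatorname{ad}v$ commutes with every operator. This includes the case $v=x$.

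At a trivalent vertex of $F$ that is not on a cycle of $\hat F$, all three edges are bridges. Then $\langle F\rangle=([v,v'],v'')=0$. So we may assume that all trivalent vertices lie on the unique cycle. In that case
$$\langle F\rangle=\pm\operatorname{tr}(S_1\cdots S_q).$$
Here $\tau(F)$ of the factors have the form $\operatorname{ad}v$ and are antisymmetric. The other factors are symmetric operators of the form
$$\Sigma=W^{(m+2)}(v_1,\dots,v_m,\cdot,\cdot).$$

We claim that $[\Sigma,S]\operatorname{ad}x=0$ for every such $\Sigma$ and every operator $S$. Equation (7) gives
$$\Sigma\operatorname{ad}x+\sum_i\Sigma_i\operatorname{ad}v_i=\operatorname{ad}v',$$
where $\Sigma_i$ is the operator of the same form with $v_i$ omitted, and $v'=W^{(m+1)}(v_1,\dots,v_m,\cdot)$. Take the commutator with $S$ and use (9):
$$[\Sigma,S]\operatorname{ad}x=-\sum_i[\Sigma_i,S]\operatorname{ad}x\;Dv_i.$$
The claim follows by induction on $m$.

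The trace contains at least one factor $\operatorname{ad}v$. By (9) and the claim, its factors can therefore be permuted freely. Transposing reverses their order and contributes the sign $(-1)^{\tau(F)}=-1$. So the trace is zero. ∎

### 4.3. At most four wheels

For $i\ne j$, let $\partial_{ij}=\partial_{ji}$ be the derivation of $\mathcal F_r$ that acts on leaves by
$$y_i\mapsto[y_i,y_j],\qquad y_j\mapsto[y_j,y_i],\qquad y_k\mapsto0\quad(k\ne i,j).$$
These are the usual infinitesimal braid derivations.

**Lemma 7.** *$\langle\partial_{ij}F\rangle=0$ for every $F\in\mathcal F_r$.*

*Proof.* Let $F_{ij}$ be the sum over all ways of replacing one leaf $y_i$ of $F$ by $[y_i,y_j]$. Apply (7) to $W_i$, with $b$ a new leaf of colour $y_j$. This gives
$$\langle F\cdot([y_i,y_j],x)\rangle+\langle F_{ij}\rangle=0.$$
Add the same identity with $i$ and $j$ exchanged. The first terms cancel. ∎

Write $F\equiv0$ if $F\in\sum_{i<j}\partial_{ij}\mathcal F_r$.

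**Lemma 8.** *If $r\le4$, $\deg F\le5$ and $\tau(F)$ is odd, then $F\equiv0$.*

*Proof.* We may take $r=4$, since the other cases follow by setting colours to zero. Throughout, $\{i,j,k,l\}=\{1,2,3,4\}$. The struts $(y_i,y_i)$ are killed by all the derivations, so they can be factored out. Put
$$s_{ij}=(y_i,y_j),\qquad Y_{ijk}=([y_i,y_j],y_k).$$
Then
$$\partial_{ij}s_{ik}=Y_{ijk},\qquad \partial_{ij}s_{jk}=-Y_{ijk},\qquad \partial_{ij}s_{ij}=\partial_{ij}s_{kl}=0.$$
The degree of $F$ is $\tau(F)$ plus its number of trees. So $\tau(F)$ is 1 or 3.

**Case $\tau=1$.** Let $Q$ be any linear functional that kills the images of all the $\partial_{ij}$. Take indeterminates $t_{ij}=t_{ji}$, and put
$$\sigma=\sum_{i<j}t_{ij}s_{ij},\qquad P_{ijk}=Q(Y_{ijk}\sigma^m).$$
The equation $Q(\partial_{ij}\sigma^{m+1})=0$ reads
$$(t_{ik}-t_{jk})P_{ijk}+(t_{il}-t_{jl})P_{ijl}=0.$$
For $ij=12,13,14$ this gives
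$$\begin{pmatrix}t_{13}-t_{23}&t_{14}-t_{24}&0\\ t_{23}-t_{12}&0&t_{14}-t_{34}\\ 0&t_{24}-t_{12}&t_{34}-t_{13}\end{pmatrix}\begin{pmatrix}P_{123}\\P_{124}\\P_{134}\end{pmatrix}=0.$$
The determinant is a nonzero polynomial, as one sees by setting $t_{13}=t_{23}$. So these three $P$'s vanish, and by symmetry all of them do. Their coefficients are nonzero multiples of the values of $Q$ on the forests with $\tau=1$. Since $Q$ was arbitrary, $F\equiv0$.

**Case $\tau=3$.** Now $F$ has the form $T$, $Ts$ or $HY$, where $s,Y,H,T$ denote trees with $2,3,4,5$ leaves. The *type* of a tree is the list of multiplicities of its colours. Up to sign, a nonzero four-leaf tree is one of
$$H_{ij}=([y_i,y_j],[y_i,y_j]),\qquad H_{i;jk}=(y_j,[y_i,[y_i,y_k]]),\qquad ([y_i,y_j],[y_k,y_l]).$$

*Step 1: every five-leaf tree is a combination of elements $\partial_{ij}H$.* Such a tree has the shape $([[a,b],c],[d,e])$. It vanishes by AS if it has at most two colours. Three types remain.

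* Type $(2,2,1)$. The free Lie algebra has dimension one in bidegree $(2,2)$. So the tree is a multiple of
$$(y_k,[y_i,[y_j,[y_i,y_j]]])=-\tfrac12\,\partial_{ik}H_{ij}.$$
* Type $(3,1,1)$. The tree is a multiple of $(y_j,(\operatorname{ad}y_i)^3y_k)$. This equals $-\partial_{ik}H_{i;jk}$ plus trees of type $(2,2,1)$.
* Type $(2,1,1,1)$. These trees are spanned by the elements $u_{jkl}=(y_i,[y_j,[y_k,[y_l,y_i]]])$. We have
$$u_{jkl}-u_{kjl}=\partial_{jk}(y_i,[y_j,[y_l,y_i]]),\qquad u_{jkl}-u_{jlk}=\partial_{kl}(y_i,[y_j,[y_k,y_i]]).$$
So $u_{jkl}$ is symmetric in its indices modulo the required elements. Also $u_{lkj}=-u_{jkl}$, which finishes this type.

Thus $T\equiv0$. Moreover $(\partial_{ij}H)\,s\equiv-H\,\partial_{ij}s$, so $Ts$ is equivalent to a combination of products $HY$.

*Step 2: $HY\equiv0$.*

* Let $H=H_{ij}$. Both $\partial_{ij}$ and $\partial_{kl}$ kill $H$, and every nonzero $Y$ is $\pm\partial_{ij}s$ or $\pm\partial_{kl}s$ for some strut $s$. So $HY\equiv0$. By the formula in Step 1, it follows that $Ts\equiv0$ whenever $T$ has type $(2,2,1)$.
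* Let $H=H_{i;jk}$. Then $\partial_{jk}H$ is a sum of trees of type $(2,2,1)$, so $H\,\partial_{jk}s\equiv0$ for every $s$. This gives $HY_{ijk}\equiv HY_{jkl}\equiv0$. By (Inv), the derivation $\delta=\partial_{li}+\partial_{lj}+\partial_{lk}$ kills $H$. Since $\delta s_{lj}=Y_{lij}+Y_{lkj}$, we get $HY_{lij}\equiv0$. Exchanging $j$ and $k$ gives $HY_{lik}\equiv0$.
* Let $H$ have four colours, and let $Y=Y_{ijk}$. Then $H=\pm\partial_{al}Y$ for some $a\in\{i,j,k\}$. So $HY=\pm\frac12\partial_{al}(Y^2)\equiv0$. ∎

### 4.4. Proof of Theorem C

Let $\ell$ be odd, and let $\langle F\rangle$ be one of the generators in Lemma 5. By (8), $\tau(F)$ is odd.

Suppose that $g\le6$. If $r\ge5$, then $b_1(\hat F)=g-r\le1$, and Lemma 6 gives $\langle F\rangle=0$. If $r\le4$, then $\deg F=g-1\le5$, and Lemmas 7 and 8 give $\langle F\rangle=0$. This proves (1).

For any $g$, Lemma 6 leaves only the generators with $r\le g-2$. There are finitely many forests of degree $g-1$ on that many colours. For each forest, $\ell$ determines the sum of the sizes of the $r$ wheels. This leaves $O(\ell^{r-1})=O(\ell^{g-3})$ choices, which proves (2). ∎
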